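\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[Line defects in last passage percolation]{A line defect in last passage percolation either pins or is invisible}
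\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider exponential last passage percolation in which the weights in a strip of bounded width around the diagonal are replaced by an arbitrary stationary, integrable field that is bounded from below. A geodesic of length $N$ meets the strip about $N^{1/3}$ times, so to first order the defect shifts passage times by as much as they fluctuate. We prove that there are nevertheless only two possibilities. Either the defect raises the time constant, or it changes passage times on scale $N$ by $o(N^{1/3})$ and the model converges to the directed landscape. In particular, the current in TASEP with finitely many fast bonds has GUE Tracy--Widom fluctuations, and no new limit law appears at the pinning threshold. The proof measures the defect along the pinned geodesic of a slightly supercritical half-space model, whose separated top curve is a random walk.
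\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Last passage percolation with a line defect}\label{S1.1}
Let $(\omega_v : v\in\Z^2)$ be independent $\Exp(1)$ variables, where $\Exp(\rho)$ is the exponential law of rate $\rho$. For $u\le v$ in $\Z^2$ the {\em last passage time} is
\[
G(u,v)=\max_{\pi}\sum_{z\in\pi}\omega_z,
\]
with $\pi$ ranging over up-right paths from $u$ to $v$. For $v=(i,j)$ we put $x(v)=i-j$ and $t(v)=i+j$. This model of last passage percolation (LPP) encodes the totally asymmetric simple exclusion process (TASEP) started with all sites $x\le 0$ occupied. The weights on the line $x(v)=x$ are the waiting times at the bond $(x,x+1)$, and $G((1,1),(N,N))$ is the time of the $N$-th jump across $(0,1)$. Johansson \cite{Joh} proved that this time has GUE Tracy--Widom fluctuations of order $N^{1/3}$ around $4N$. Dauvergne and Vir\'ag \cite{DV} proved that the whole field $G$ converges to the directed landscape of \cite{DOV}.

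We modify the model near the diagonal as follows.

\begin{definition}\label{Def.Defect}
Fix $b\in\Z_{\ge0}$ and $B\ge 0$. A {\em line defect} is a random field $\xi=(\xi_v:|x(v)|\le b)$, independent of $\omega$, such that $\xi_v\ge -B$, $\E|\xi_v|<\infty$, and the law of $\xi$ is invariant under the shift by $(1,1)$. We write $G^\xi$ for the passage times when $\omega_v$ is replaced by $\xi_v$ for $|x(v)|\le b$. The {\em time constant} of the defect is
\[
\mu(\xi)=\lim_{N\to\infty}N^{-1}\E\, G^\xi((1,1),(N,N)).
\]
The limit exists and is at least $4$, see Section \ref{S2.3}. We say that $\xi$ {\em pins} if $\mu(\xi)>4$.
\end{definition}

Janowsky and Lebowitz \cite{JL92,JL94} asked when a local change of this kind has a global effect. Their example was a single bond of rate $\rho\neq 1$. Basu, Sidoravicius and Sly \cite{BSS} proved that every slow bond ($\rho<1$) pins, and the fluctuations are then Gaussian, see \cite{BSaS}. A fast bond ($\rho>1$) does not pin, and Costin, Lebowitz, Speer and Troiani \cite[Section 1]{CLST} record the expectation that its effect is only local.

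This paper treats the question at the level of fluctuations: {\em can a defect that does not pin change the scaling limit?} There are two reasons to think that it might. The first is that the perturbation is marginal. A geodesic of length $N$ has of order $N^{1/3}$ vertices on the diagonal \cite{SSZ,GZ}, so a fast bond lowers its weight by an amount comparable to the fluctuations of $G$. The resulting bound $|G^\xi-G|=O(N^{1/3})$ gives tightness, but leaves the limit law undetermined. The second reason is that the answer is yes for symmetrized LPP. Baik and Rains \cite{BR} found GSE fluctuations below the pinning threshold and GOE fluctuations at the threshold, with the same time constant in both cases.

We show that without the symmetry the answer is no, for every line defect. We are not aware of an earlier result that identifies the limit law for a fast bond of any fixed rate.

\subsection{Main results}\label{S1.2}
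The next definition fixes the scaling.

\begin{definition}\label{Def.Scaling}
For $K,N\ge1$ let $\mathcal{D}_{K,N}$ be the set of pairs $u\le v$ in $\Z^2$ such that
\[
|x(u)|,|x(v)|\le KN^{2/3},\qquad |t(u)|,|t(v)|\le KN,\qquad t(v)-t(u)\ge N/K.
\]
Let $v_N(x,s)$ be a vertex nearest to $(sN+2^{2/3}xN^{2/3},\,sN-2^{2/3}xN^{2/3})$. On the set $\R^4_\uparrow=\{(x,s;y,t):s<t\}$ define
\[
\mathcal{G}^\xi_N(x,s;y,t)=2^{-4/3}N^{-1/3}\left(G^\xi(v_N(x,s),v_N(y,t))-4(t-s)N\right).
\]
\end{definition}

Our main result is proved in Section \ref{S5.3}.

\begin{theorem}\label{Thm.Main}
Let $\xi$ be a line defect with $\mu(\xi)=4$. Then for every $K\ge1$
\begin{equation}\label{Eq.Main}
N^{-1/3}\max_{(u,v)\in\mathcal{D}_{K,N}}\left|G^\xi(u,v)-G(u,v)\right|\longrightarrow 0\quad\mbox{in probability.}
\end{equation}
Consequently, $\mathcal{G}_N^\xi$ converges in law to the directed landscape, uniformly on compact subsets of $\R^4_\uparrow$, and $2^{-4/3}N^{-1/3}(G^\xi((1,1),(N,N))-4N)$ converges to the GUE Tracy--Widom law.
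\end{theorem}

\begin{remark}
The hypothesis is necessary. If $\mu(\xi)>4$, then by the subadditive ergodic theorem $G^\xi-G$ grows linearly along the diagonal with positive probability. The defect need not be small, comparable with $\omega$, mixing, or even ergodic.
\end{remark}

We record three consequences, whose proofs are in Section \ref{S5.4}. The first concerns fast bonds.

\begin{corollary}\label{Cor.Fast}
Consider TASEP with step initial condition in which finitely many bonds have arbitrary rates in $[1,\infty]$ and all others have rate $1$. If $J_t$ is the number of jumps across $(0,1)$ up to time $t$, then $2^{4/3}t^{-1/3}(t/4-J_t)$ converges to the GUE Tracy--Widom law.
\end{corollary}

The second says that the critical point of the pinning transition has no limit law of its own.

\begin{corollary}\label{Cor.Critical}
Let $\xi$ be a bounded line defect. There is $h_c\in\R$ such that $\xi+h$ pins for $h>h_c$, while the conclusions of Theorem \ref{Thm.Main} hold for $\xi+h$ whenever $h\le h_c$, including $h=h_c$.
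\end{corollary}

The third uses the theorem in reverse: a defect that is visible on scale $N^{1/3}$ has to pin.

\begin{corollary}\label{Cor.Pin}
Let $b=0$. A line defect $\xi$ pins in each of the following cases.
\begin{enumerate}
\item $\xi_v=\omega'_v+\chi_v$, where the $\omega'_v$ are i.i.d.\ $\Exp(1)$, and $\chi\ge0$ is stationary, independent of $\omega'$ and not almost surely zero.
\item The $\xi_v$ are i.i.d.\ and $\limsup_{z\to\infty}z^3\P(\xi_v>z)>0$, whatever their mean.
\end{enumerate}
\end{corollary}
Case (1) contains the slow bond theorem of \cite{BSS}, and allows any stationary pattern of delays.

The picture behind Theorem \ref{Thm.Main} is the following. On each scale where the defect is visible, a path can profit by adapting to it, and this is so whether the defect attracts or repels. Because the perturbation is marginal, the profits from different scales have the same size. A defect that stays visible on infinitely many scales therefore earns an unbounded total profit, and it pins.

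\subsection{Main ideas and paper outline}\label{S1.3}
To make this picture rigorous we compare $G^\xi$ with $G$ along one unperturbed geodesic, on all scales at once. This geodesic should be stationary in time, and we must be able to make it pass through prescribed places. We obtain it from curve separation. Dimitrov and Zhou \cite{DZ} showed that a supercritical boundary in half-space LPP detaches the top curve of the associated line ensemble. That curve then behaves as a free random walk, and the others keep their bulk statistics. Their interpretation is that the leading path is held near the boundary. We use this mechanism as a measuring device for a model that has no boundary. We insert an auxiliary wall, supercritical by an amount $R^{-1}$. It holds a geodesic $\gamma$ at distance of order $R^2$, so that on shorter scales $\gamma$ is a bulk geodesic. Its position is decided by two top curves, one run forward and one backward in time. No lower curve constrains them, so we may resample them freely in a window and thereby steer $\gamma$. We do not need the limit theorems of \cite{DZ}, because we work in the stationary regime of \cite{BFO}, where the separated curve is exactly a random walk. This is carried out in Section \ref{S3}, after some uniform estimates in Section \ref{S2}.

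In Section \ref{S4} we place the defect at distance $w$ from the wall. We record how much the best path between two points of $\gamma$, a time $s$ apart, gains over $\gamma$ itself. We then sum the expected gain over about $R^2$ values of $w$. The sum is superadditive in $s$. If the defect does not pin, then the wall and the defect together raise the time constant by only $O(R^{-2})$, and the sum is at most $Cs$ uniformly in $R$. By Fekete's lemma it is asymptotically additive. Steering turns this into Proposition \ref{Prop.Additive}, which says that unperturbed geodesics are asymptotically also geodesics of the perturbed model.

Section \ref{S5} shows that this property determines the limit. Away from the defect, the difference between a subsequential limit and the directed landscape is continuous. Since geodesics coalesce, it takes only countably many values. It is therefore locally constant, and we check that the constants vanish.

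\subsection{Related works and future directions}\label{S1.4}
The marginality of a columnar defect was recognized in the physics literature, see \cite{BK,HN}, and simulations of the fast bond appear in \cite{HTdN}. Averaging over translates of the defect and collecting improvements from many scales are ideas of Basu, Sidoravicius and Sly \cite{BSS}. Sarkar, Sly and Zhang \cite{SSZ} proved that a slow bond of rate $1-\epsilon$ changes the time constant by less than any power of $\epsilon$. Their induction also shows that this defect has little effect on scales polynomial in $\epsilon^{-1}$. In both papers the perturbation has a sign, and the object of study is the time constant. Local constancy of differences of passage times as a consequence of coalescence goes back to \cite{BGH}. For the scaling limits of half-space models, which do depend on the boundary, we refer to \cite{DaZ,DDY}. A random walk description of a separated top curve was used by Das and Zhu \cite{DasZhu} to locate the endpoint of a pinned polymer.

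Our proof gives no rate in \eqref{Eq.Main}. The renormalization heuristics of \cite{BK,HN} suggest that for a fast bond the rate is $1/\log N$. We also say nothing about fluctuations when a general defect pins. In that case it would be interesting to know whether the curves below the separated ones converge to the Airy line ensemble, as they do in \cite{DZ}.

\section{Preliminary estimates}\label{S2}
This section sets up coordinates, lists the results we take from the literature, and derives bounds that hold for all paths in a time window at once. The letters $C,c$ denote positive constants that may change from line to line. They may depend on $b$, $B$ and on parameters declared fixed, but never on the scales $r,R,s$.

\subsection{Notation}\label{S2.1}
We draw the vertex $v$ at position $x(v)$ and time $t(v)+1/2$. The midpoints of the edges then form the set $(\Z+1/2)\times\Z$, whose elements we call {\em points}. Paths will run from a point to a point. A path on the time interval $[s,t]$ has $t-s$ vertices, and its first and last vertex are determined by its endpoints. Two positions at distance $d$ are joined by a path of any duration at least $d+1$. The {\em length} of a path is its centered weight
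\[
W(\pi)=\sum_{v\in\pi}(\omega_v-2).
\]
We let $T(p,q)$ be the maximal length of a path from $p$ to $q$, and call a maximizer a {\em geodesic}. Up to the centering, $T(p,q)$ is the passage time $G$ from the first to the last vertex. Lengths add under concatenation, so $T(p,q)=\max_m[T(p,m)+T(m,q)]$, with $m$ ranging over the points at any given intermediate time.

For $w\in2\Z$ we write $W^w$ and $T^w$ for lengths and passage times when the defect is translated to the strip $|x-w|\le b$. Thus $T^0$ is the centered form of $G^\xi$. A path {\em in} a time interval $J$ is one whose time interval is contained in $J$. We write $\osc(\pi)$ for the diameter of the set of positions of $\pi$ at integer times, and $\dist(y,\pi)$ for the distance from $y$ to this set.

\subsection{Results from the literature}\label{S2.2}
For $r\ge1$ put $\cL_r(x,s;y,t)=r^{-1}T(p,q)$, where $p,q$ are points nearest to $(xr^2,sr^3)$ and $(yr^2,tr^3)$. Let $\cL(x,s;y,t)=2\cL_0(x/2,s;y/2,t)$, where $\cL_0$ is the directed landscape.

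\begin{proposition}\label{Prop.DL}
\begin{enumerate}
\item[(a)] \cite{DV} As $r\to\infty$, $\cL_r$ converges in law to $\cL$, uniformly on compact subsets of $\R^4_\uparrow$.
\item[(b)] \cite{DOV} The function $\cL$ is continuous. The law of $\zeta^{-1/3}\cL(x\zeta^{2/3},s\zeta;y\zeta^{2/3},t\zeta)$ does not depend on $\zeta>0$. Almost surely all pairs in $\R^4_\uparrow$ are joined by geodesics, which are continuous paths, and the geodesic is unique for every rational pair.
\item[(c)] \cite[Lemmas 3.1 and 3.3]{DSV}, see also \cite{BaGH}. Almost surely the following holds. If $\Gamma_n$ are the geodesics of rational pairs that converge to $(x,s;y,t)\in\R^4_\uparrow$, then there are a subsequence and a geodesic $\Gamma$ from $(x,s)$ to $(y,t)$ such that, for each $u\in(s,t)$, eventually $\Gamma_n(u)=\Gamma(u)$ along this subsequence.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{Prop.Tails}
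\begin{enumerate}
\item[(a)] \cite[Theorem 4.2]{BGZ} Let $p,q$ be points at time distance $s\ge C$ and spatial distance at most $20s^{2/3}$. With probability at least $1-Ce^{-cz}$, some path from $p$ to $q$ stays within distance $2s^{2/3}$ of the segment $pq$ and has length at least $-zs^{1/3}$.
\item[(b)] \cite{BCS,Sep} For $\rho\in[1/4,3/4]$ there is a random function $h$ on $\Z^2$, with stationary increments, that satisfies $h(v)=\omega_v+\max(h(v-e_1),h(v-e_2))$. Its increments across horizontal and vertical edges are $\Exp(\rho)$ and $\Exp(1-\rho)$, and they are independent along down-right paths.
\item[(c)] \cite{Bha,EJS} If $v\ge u$, $t(v)-t(u)=s\geq 1$, and $v-u$ is within distance $2$ of the ray spanned by $(\rho^2,(1-\rho)^2)$, then $h(v)-h(u)$ differs from its mean by more than $zs^{1/3}$ with probability at most $Ce^{-cz}$.
\end{enumerate}
\end{proposition}

\subsection{Uniform bounds on path lengths}\label{S2.3}
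The first lemma bounds every path from above, with a penalty for sideways movement.

\begin{lemma}\label{Lem.Upper}
Let $r\ge1$, $y\in\R$, and let $J$ be a time interval of length at most $r^3$. There is a function $\Lambda\ge0$ of the weights in $J$ with $\P(\Lambda>z)\le Ce^{-cz}$, such that every path $\pi$ in $J$ satisfies
\begin{equation}\label{Eq.Upper}
W(\pi)\le r\left[\Lambda-10r^{-2}\osc(\pi)+\left(r^{-2}\dist(y,\pi)\right)^{1/8}\right].
\end{equation}
\end{lemma}
\begin{proof}
Let $\Lambda$ be the least non-negative number for which \eqref{Eq.Upper} holds. If $r<40$, paths have boundedly many vertices and a union bound suffices. Otherwise take $h$ as in Proposition \ref{Prop.Tails} with $\rho=1/2\pm10/r$. For a point $p=(x,s)$, let $h(p)$ be the value at the earlier vertex of its edge, minus $2s$. The recursion for $h$ gives $T(p,q)\le h(q)-h(p)$. If $p,q$ have times in $J$ and positions $x,x'$, then for one of the two signs
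\[
\E[h(q)-h(p)]\le Cr-40|x-x'|/r.
\]

Let $\bar h$ be $h$ with its increments centered. Over a spatial distance $d$ the increments of $\bar h$ have exponential tails on scale $d^{1/2}$. Over a time $s\le r^3$ they have exponential tails on scale $s^{1/3}$. This follows from Proposition \ref{Prop.Tails}(c), since in time $s$ the ray moves sideways by at most $Cs/r\le Cs^{2/3}$. By dyadic chaining, the oscillation of $\bar h$ on each box $Q_i=[y+ir^2,y+(i+1)r^2]\times J$ has exponential tails on scale $r$. Together with a Chernoff bound for the spatial increment between two boxes, this shows that
\[
|\bar h(q)-\bar h(p)|\le r\left(z+|i-j|+|i|^{1/8}/3\right)\quad\mbox{for all }p\in Q_i,\ q\in Q_j
\]
fails with probability at most $C\exp(-c(z+|i-j|+|i|^{1/8}))$. We sum over $i,j$ and both signs. Outside an event of probability $Ce^{-cz}$, we get for all $i$, all $p\in Q_i$ and all $q$ that
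\[
T(p,q)\le r\left(z+C+|i|^{1/8}/3\right)-39|x-x'|/r.
\]
Cut $\pi$ at a leftmost and a rightmost point and apply this to the three pieces. One piece has displacement $\osc(\pi)$, and each has $|i|^{1/8}\le(r^{-2}\dist(y,\pi))^{1/8}+r^{-2}\osc(\pi)+2$. Hence $\Lambda\le3z+C$.
\end{proof}

The second lemma supplies long paths that stay on one side of their endpoints.

\begin{lemma}\label{Lem.Connect}
There is a constant $C_0\geq 1$ with the following property. Let $r\ge1$ and let $Q$ be a box of width $2r^2$ and duration $r^3$. There is a function $\Lambda'\ge0$ of the weights in the time interval of $Q$, with $\E\Lambda'\le C$, such that any points $(x,s),(y,t)\in Q$ with $s<t$ and $|x-y|\le(t-s)^{2/3}/2$ are joined by a path $\pi$ that satisfies:
\begin{enumerate}
\item all vertices but the first and the last have positions in $(\min(x,y),\max(x,y)+C_0r^2)$;
\item $W(\pi)\ge-\Lambda'r^{1/4}(t-s)^{1/4}$, even if the first and last weights are replaced by $-B$.
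\end{enumerate}
The same holds with left and right exchanged.
\end{lemma}
\begin{proof}
Let $\ell_0$ be a large power of $2$. If $t-s<7\ell_0$, any path satisfying (1) will do, provided $\Lambda'\ge C$. Otherwise let $\ell_*$ be the largest power of $2$ with $7\ell_*\le t-s$. For each power of two $\ell\in[\ell_0,r^3]$ fix a grid of points with time spacing $\ell$ and spatial spacing $\lceil\ell^{2/3}\rceil$. For $\ell\le\ell_*$ choose grid points
\begin{align*}
p_\ell&\in[x+20\ell^{2/3},x+22\ell^{2/3}]\times[s+2\ell,s+3\ell),\\
q_\ell&\in[y+20\ell^{2/3},y+22\ell^{2/3}]\times(t-3\ell,t-2\ell].
\end{align*}
We visit $p_{\ell_0},p_{2\ell_0},\dots,p_{\ell_*},q_{\ell_*},\dots,q_{\ell_0}$ in this order. Consecutive points are linked by the best path confined as in Proposition \ref{Prop.Tails}(a). A link of scale $\ell$ has duration between $\ell$ and $10\ell$, so it satisfies (1). The two end pieces have bounded duration. We choose them to satisfy (1) and bound their weights below by $-B$.

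As the endpoints range over $Q$, at most $C(r^3/\ell)^{5/3}$ links of scale $\ell$ occur. Let $\Lambda_\ell$ be the largest negative part of their lengths. Then
\[
\E\Lambda_\ell\le C\ell^{1/3}\log(2r^3/\ell)\le C(r\ell)^{1/4}(\ell/r^3)^{1/24},
\]
and we may take $\Lambda'=C+C\sum_\ell(r\ell)^{-1/4}\Lambda_\ell$.
\end{proof}

For a position $y$ and a time $s$, the sequence $\E T^w((y,s),(y,s+n))$ is superadditive along even $n$, and it is at most $Cn$ with $C$ depending on $\xi$. Its growth rate does not depend on $y,s$ or $w$, because two fixed positions can be joined at bounded cost. So $\mu(\xi)$ exists, and the rate is $(\mu(\xi)-4)/2$. Lemma \ref{Lem.Connect} at the edge of the strip shows that the rate is non-negative. {\em From here through Section \ref{S5.3} we assume that $\mu(\xi)=4$.} By Fekete's lemma this means
\begin{equation}\label{Eq.Unpinned}
\E\, T^w((y,s),(y,s+n))\le0\quad\mbox{for all even }n\ge0.
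\end{equation}

\begin{lemma}\label{Lem.Ydef}
Let $r\geq 1$ and let $J$ have length at most $r^3$. Let $Y\ge0$ be the maximum of $W^0(\pi)$ over paths in $J$ whose endpoints both have positions in $[-b-1/2,b+1/2]$. Then $\E Y\le Cr$.
\end{lemma}
\begin{proof}
Let $[s,t]$ be a shortest interval of even length that contains $J$ with a margin of $2b+2$ on each side, and put $y=b+1/2$. Extend a maximizing path by $2b+2$ steps at each end, so that it starts and ends at position $y$. This has bounded cost. Extend it further to $[s,t]$ by Lemma \ref{Lem.Connect}. We get $Y\le T^0((y,s),(y,t))+C\Lambda'r+C$, and \eqref{Eq.Unpinned} finishes the proof.
\end{proof}

\section{The supercritical half-space model}\label{S3}
Here we construct the pinned geodesic and show, in Proposition \ref{Prop.Steer}, that it can be steered. The defect plays no role in this section.

\subsection{The pinned geodesic}\label{S3.1}
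Let $R\ge10$ be an even integer and $\delta=1/R$. We call the line $x=0$ the {\em wall}. In the half-space model, paths may not use vertices with $x<0$, and the weight of a vertex on the wall is $\omega_v/(1/2-\delta)$. Endpoints have positions in $\mathsf{P}=\{1/2,3/2,\dots\}$. We write $\hat W$ and $H$ for the centered lengths and passage times. The critical rate on the wall is $1/2$, so this model is supercritical. Let $\nu$ be the law of $X-X'$, where $X\sim\Exp(1/2+\delta)$ and $X'\sim\Exp(1/2-\delta)$ are independent.

The following is the stationary model of \cite{BFO}, run in both directions of time.

\begin{lemma}\label{Lem.Stationary}
On an extension of the probability space there are functions $f_t,g_t:\mathsf{P}\to\R$, $t\in\Z$, such that for $s\le t$
\[
f_t(y)=\max_x\left[f_s(x)+H((x,s),(y,t))\right],\qquad g_s(x)=\max_y\left[H((x,s),(y,t))+g_t(y)\right],
\]
and the following statements hold.
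\begin{enumerate}
\item[(a)] For $s\le t$, the increments of $f_s$, the weights in $[s,t]$ and the increments of $g_t$ are independent.
\item[(b)] The increments of $f_t+g_t$ are i.i.d.\ with law $\nu$. They come alternately from $f_t$ and from $g_t$, the other function having increment zero.
\item[(c)] The joint law of the weights and the increments is invariant under time shifts by $2$.
\item[(d)] $\E[f_{t+2}(1/2)-f_t(1/2)]=16\delta^2/(1-4\delta^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We recall the Burke property. Let $h$ solve the uncentered half-space last passage recursion, and suppose that along some row its increments $h(x+1)-h(x-1)$ are i.i.d.\ with law $\nu$. Consider a vertex of the next row off the wall, with weight $\omega$, lying over an increment $\Delta$. Its value exceeds those of its left and right predecessors by $\omega+\Delta_+$ and $\omega+\Delta_-$. This pair has the law of $(X,X')$, because $\min(X,X')$ is $\Exp(1)$ and independent of $X-X'$. A vertex on the wall exceeds its only predecessor by a copy of $X'$. All these differences are independent, so the increments along the new row are again i.i.d.\ with law $\nu$.

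Define $f_t(x)$ as the value of $h$ at the earlier vertex of the edge with midpoint $(x,t)$, minus $2t$. Define $g_t$ in the same way with time reversed. Adjacent edges share alternately their earlier and their later vertex, which gives (b). Start $f$ at time $-2n$ and $g$ at time $2n$, independently of each other and of the weights. The resulting laws are consistent in $n$, and Kolmogorov's extension theorem gives (a) and (c). Finally, the mean in (d) is $\E X+\E X'-4$.
\end{proof}

We take $\xi$ independent of all these variables. Note that $\E e^{\delta(X-X')}=1-4\delta^2$. So for a random walk $S$ with steps of law $\nu$, the maximal inequality for supermartingales gives
\begin{equation}\label{Eq.Chernoff}
\P\Big(\sup_{j\ge d}S_j\ge-z\Big)\le e^{\delta z-4\delta^2d}.
\end{equation}
Hence $f_t+g_t$ has an almost surely unique maximizer $\gamma(t)$, with exponential tails on scale $R^2$. By the two recursions, for $s<t$
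\begin{equation}\label{Eq.Argmax}
(\gamma(s),\gamma(t))\mbox{ is the maximizer of }(x,y)\mapsto f_s(x)+H((x,s),(y,t))+g_t(y).
\end{equation}
The points $\gamma_t=(\gamma(t),t)$ therefore form a bi-infinite half-space geodesic $\gamma$, which we call the {\em pinned geodesic}. Its restriction to $[0,s]$ has length $f_s(\gamma(s))-f_0(\gamma(0))$. The variables $f_t(\gamma(t))-f_t(1/2)$ are integrable, so (c) and (d) give
\begin{equation}\label{Eq.MeanGamma}
\E\,\hat W(\gamma[0,s])=\frac{8\delta^2s}{1-4\delta^2}\quad\mbox{for even }s\geq 0.
\end{equation}

\subsection{The top curves near their maximum}\label{S3.2}
Fix an even $s\geq 2$ and put $r=s^{1/3}$, $f=f_0$, $g=g_s$ and $Z=f+g$. By Lemma \ref{Lem.Stationary}, $Z$ is a random walk with steps of law $\nu$. Let $m$ be its maximizer. Unlike $\gamma(0)$, the position $m$ is independent of the weights in $[0,s]$.

\begin{lemma}\label{Lem.Walk}
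There is a random variable $V\ge0$, tight uniformly in $s$ and $R\ge r$, such that for all $z=m+xr^2$ and $z'=m+x'r^2$ in $\mathsf{P}$, and for $\phi\in\{f,g\}$,
\begin{align}
Z(z)-Z(m)&\le r\left[V-|x|^{1/4}\right],\label{Eq.Repel}\\
|\phi(z)-\phi(z')|&\le r\left[6|x-x'|+V(1+|x|+|x'|)^{1/8}\right].\label{Eq.Modulus}
\end{align}
\end{lemma}
\begin{proof}
We first describe the walk seen from its maximum, and then prove the two inequalities.

\step{1} Fix a sign, and let $\P^*$ be the law of $S_j=Z(m\pm j)-Z(m)$. On the left side this process is killed when it leaves $\mathsf{P}$. Under $\P$, let $S$ be a free walk with steps distributed as $\pm(X-X')$, and put $\tau=\min\{j\ge1:S_j\ge0\}$. We claim that for every stopping time $\sigma$
\begin{equation}\label{Eq.Htransform}
\P^*(\sigma<\infty,\ S\mbox{ is alive at time }\sigma)=\E\left[{\bf 1}\{\sigma<\tau\}U(-S_\sigma)\right],
\end{equation}
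where
\[
U(z)=\frac{(1/2+\delta)-(1/2-\delta)e^{-2\delta z}}{2\delta}\ \mbox{ on the right},\qquad U(z)=1+(1/2-\delta)z\ \mbox{ on the left}.
\]
Indeed, the event that $m$ takes a given value is the intersection of two independent events, one for each side. So on the right $\P^*$ is $\P$ conditioned on $\tau=\infty$, and \eqref{Eq.Htransform} holds with $U(z)=\P(\sup S\le z)/\P(\sup S\le0)$. On the left, summing over the values of $m$ shows that the probability in \eqref{Eq.Htransform} is $\E(\tau-\sigma)_+/\E\tau$. So \eqref{Eq.Htransform} holds with $U(z)$ equal to the mean time to exceed $z$, divided by $\E\tau$. Overshoots are exponential, and optional stopping gives the stated formulas. In both cases $U$ is increasing and $1$-Lipschitz with $U(0)=1$. On the right we also have $U\le R$.

We will use that
\begin{equation}\label{Eq.Ballot}
\P(\tau>d)\le C\min(d,R^2)^{-1/2}\ \mbox{ on the right},\qquad\P(\tau>d)\le Cd^{-1/2}\ \mbox{ on the left}.
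\end{equation}
To see this, recall the identity $\sum_{n\ge0}\P(\tau>n)\theta^n=\exp(\sum_{n\ge1}\P(S_n<0)\theta^n/n)$ from \cite[Section XII.7]{Fel}. The Berry--Esseen theorem gives $\P(S_n<0)\le1/2+Cn^{-1/2}+Cn^{1/2}/R$, and the last term can be dropped on the left. Taking $\theta=1-1/d$ and using that $\P(\tau>n)$ is decreasing, we obtain \eqref{Eq.Ballot}.

\step{2} We claim that for $d\ge1$ and $z\geq 0$
\begin{equation}\label{Eq.Return}
\P^*(S_j\ge-z\mbox{ for some }j\ge d)\le C(1+z)d^{-1/2}.
\end{equation}
We may assume $z\le d^{1/2}$. Let $\sigma$ be the first such $j$. By \eqref{Eq.Htransform} the probability is at most $(1+z)\P(\sigma<\tau)$. So \eqref{Eq.Ballot} proves the claim, except on the right when $d>R^2$. In that case $\sigma<\tau$ forces $\tau>\lfloor d/2\rfloor$ and $S_\sigma-S_{\lfloor d/2\rfloor}\ge-z$. By \eqref{Eq.Chernoff} and \eqref{Eq.Ballot} this has probability at most $CR^{-1}e^{-d/R^2}\le Cd^{-1/2}$, as needed.

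For $d=\lceil 2^kr^2\rceil$ and $z=2^{1+k/4}r$, the bound in \eqref{Eq.Return} is at most $C2^{-k/4}$. Summing over $k\ge k_0$, we see that \eqref{Eq.Repel} holds with $V=2^{k_0/4}$, except with probability $C2^{-k_0/4}$.

\step{3} For $d=1,2,4,\dots$ let $D_d\ge0$ be the maximum of $|\phi(z)-\phi(z')|-6|z-z'|/r$, over $\phi\in\{f,g\}$ and over $z,z'$ on the chosen side of $m$ at distances in $[d,2d]$ from it. The increments of $f$ and $g$ are, in some order, the even and the odd steps of $S$. So $D_d$ is a function of the steps $d+1,\dots,2d$. The drift of $\phi$ is at most $5\delta\le5/r$ per site in absolute value. Cutting $[d,2d]$ into blocks of length at most $r^2$ and using exponential maximal inequalities, we get for the free walk
\[
\P\left(D_d>z\min(d^{1/2},r)\right)\le C(1+d/r^2)e^{-cz}.
\]
Let $\Theta=\max_{d\le j\le2d}(S_d-S_j)$ on the left, and the minimum of this quantity and $R$ on the right. By \eqref{Eq.Ballot} and Doob's inequality, $\P(\tau>d)\|\Theta\|_2\le C$. Apply \eqref{Eq.Htransform} at the first time in $(d,2d]$ at which the steps seen so far show that $D_d>\lambda$. This gives
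\[
\P^*(D_d>\lambda)\le\E\left[{\bf 1}\{\tau>d,\ D_d>\lambda\}(U(-S_d)+\Theta)\right]\le C\,\P(D_d>\lambda)^{1/2},
\]
where we used $\E[{\bf 1}\{\tau>d\}U(-S_d)]\le1$, independence of the steps, and the Cauchy--Schwarz inequality. Hence $\E^*D_d\le C\min(d^{1/2},r)\log(2+d/r^2)$. Also $\E^*|S_1|\le C$ by \eqref{Eq.Htransform}. It follows that
\[
r^{-1}|S_1|+r^{-1}\sum_d(1+d/r^2)^{-1/8}D_d
\]
has bounded mean. Cutting the interval between $z$ and $z'$ at $m$ and at the dyadic distances from $m$, we obtain \eqref{Eq.Modulus} with $V$ equal to the sum of these variables over the two sides.
\end{proof}

\subsection{Steering the pinned geodesic}\label{S3.3}
Fix $A\ge1$, whose value is chosen in Lemma \ref{Lem.WallDefect}, and put
\[
\cW=2\Z\cap[AR^2,4AR^2].
\]
Fix $K\ge1$ and non-empty open intervals $I,I'\subset(-K,K)$. For $w\in\cW$ write
\[
H_w(x,x')=r^{-1}H((w+xr^2,0),(w+x'r^2,s))
\]
whenever both positions are in $\mathsf{P}$. Let $x_0,x_0'$ be admissible values nearest to the centers of $I,I'$. We let $\mathsf{Reg}_w$ be the event that $H_w(x_0,x_0')\ge-K$ and
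\begin{equation}\label{Eq.Reg}
H_w(x,x')\le K+\psi(x,x')\mbox{ for all }x,x',\quad\mbox{where }\psi(x,x')=|x|^{1/8}+|x'|^{1/8}-10|x-x'|.
\end{equation}
Let $\mathcal{F}$ be the $\sigma$-algebra generated by $\xi$ and the weights in $[0,s]$.

\begin{proposition}\label{Prop.Steer}
There is $c>0$, depending only on $A,K,I,I'$, such that the following holds for all large even $s$ and all $R$ large in terms of $s$. There are numbers $\beta_w\ge0$ with $\sum_{w\in\cW}\beta_w\ge cr^2$ such that
\[
\P\left(\gamma(0)\in w+r^2I,\ \gamma(s)\in w+r^2I'\ \middle|\ \mathcal{F}\right)\ge\beta_w\quad\mbox{on }\mathsf{Reg}_w.
\]
\end{proposition}
\begin{proof}
Fix $w$. Up to an additive constant we can write $r^{-1}f(w+xr^2)=f^{\rm in}(x)+f^{\rm out}(x)$. Here $f^{\rm in}$ carries the increments inside $[-K,K]$ and vanishes to the left of this window, while $f^{\rm out}$ carries the other increments and vanishes on the window. Decompose $g$ in the same way, and define
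\[
\mathsf{Out}_w=\left\{f^{\rm out}(x)+g^{\rm out}(x')+\psi(x,x')\le M\mbox{ for all }x,x'\right\}.
\]
We claim that for a suitable constant $M$
\begin{equation}\label{Eq.Out}
\sum_{w\in\cW}\P(\mathsf{Out}_w)\ge cr^2.
\end{equation}
Step 1 deduces the proposition from this claim, and Step 2 proves it.

\step{1} Let $F,F'\ge0$ be tent functions of height $L=M+2K+6$, which vanish outside $I,I'$ and peak at their centers. Let $\mathsf{In}_w$ be the event that $|f^{\rm in}-F|\le1$ and $|g^{\rm in}-F'|\le1$ everywhere. By Donsker's theorem and the full support of Wiener measure, $\P(\mathsf{In}_w)\ge c$ for large $s$ and $R\ge r$.

On $\mathsf{Reg}_w\cap\mathsf{In}_w\cap\mathsf{Out}_w$, consider the function maximized in \eqref{Eq.Argmax}, in the present units. It is everywhere at most $F(x)+F'(x')+M+K+2$. At $(x_0,x_0')$ it is at least $2L-K-3$ for large $s$. Since $2L-K-3>L+M+K+2$, both $F$ and $F'$ are positive at the maximizer. By Lemma \ref{Lem.Stationary}, the events $\mathsf{In}_w$, $\mathsf{Out}_w$ and the $\sigma$-algebra $\mathcal{F}$ are independent. So we may take $\beta_w=\P(\mathsf{In}_w)\P(\mathsf{Out}_w)$.

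\step{2} By Donsker's theorem and \eqref{Eq.Chernoff}, $m/R^2$ converges in law to the maximizer of a Brownian motion with negative drift on $[0,\infty)$. This law has full support. So by Lemma \ref{Lem.Walk} there is a constant $V_0$ such that, for large $R$,
\[
\P\left(m\in[2AR^2,3AR^2],\ V\le V_0\right)\ge c.
\]
On this event, \eqref{Eq.Repel} and \eqref{Eq.Modulus} give
\[
r^{-1}\left[f(m+xr^2)+g(m+x'r^2)-Z(m)\right]\le V_0-|x|^{1/4}+6|x-x'|+V_0(1+|x|+|x'|)^{1/8}.
\]
Since $|x'|\le|x|+|x-x'|$, the sum of the right side and $\psi(x,x')$ is bounded above by a constant. Let $w$ be even with $|w-m|\le r^2$, so that $w\in\cW$. Moving the origin from $m$ to $w$ changes $\psi$ by at most $2$. By \eqref{Eq.Modulus}, $f^{\rm in}$ and $g^{\rm in}$ are bounded in terms of $K$ and $V_0$. Hence $\mathsf{Out}_w$ holds for all these $w$, if $M$ is large in terms of $K$ and $V_0$. There are at least $r^2-1$ of them, which proves \eqref{Eq.Out}.
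\end{proof}

\section{Asymptotic additivity along geodesics}\label{S4}
Let $p,q$ be points at times $0$ and $s$, and let $0<\sigma<s$. Let $m$ be the point at time $\sigma$ of the {\em unperturbed} geodesic from $p$ to $q$, which is almost surely unique. Put
\[
\Delta_\sigma(p,q)=T^0(p,q)-T^0(p,m)-T^0(m,q)\ge0.
\]
This is what the perturbed model loses when it is forced through $m$. The present section proves that this loss is negligible, in the following sense.

\begin{proposition}\label{Prop.Additive}
Fix $\alpha>0$ and non-empty bounded open intervals $I,I'$. For even $0<\sigma<s$ put $r=s^{1/3}$, and let $E_{\sigma,s}$ be the event that $\Delta_\sigma(p,q)\ge\alpha r$ for all points $p\in r^2I\times\{0\}$ and $q\in r^2I'\times\{s\}$. Then $\P(E_{\sigma,s})\to0$ as $\min(\sigma,s-\sigma)\to\infty$.
\end{proposition}

The proof is in Section \ref{S4.2}. It rests on a bound for the model that has both the wall and the defect.

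\subsection{The wall and the defect together}\label{S4.1}
For $w\in\cW$ let $\hat W^w$ and $H^w$ denote lengths and passage times in the half-space model with the defect on the strip $|x-w|\le b$. The path $\gamma$ is still the pinned geodesic of the model without the defect.

\begin{lemma}\label{Lem.WallDefect}
If $A$ is a large enough constant, then for all large $R$, all $w\in\cW$ and all even $s\ge2$,
\[
\E\, H^w(\gamma_0,\gamma_s)\le CsR^{-2}.
\]
\end{lemma}
\begin{proof}
Let $y=w-b-1/2$ be the left edge of the strip. We will show that for even $n$
\begin{equation}\label{Eq.WallDefect}
\E\,H^w((y,0),(y,n))\le CR\,(nR^{-3}+1).
\end{equation}
Steps 1 and 2 prove this by removing the visits to the wall, and Step 3 deduces the lemma.

\step{1} Let $J$ be a time interval of length $R^3$. Let $Y'$ be the maximum of $\hat W$ over paths in $J$ that start and end at position $1/2$. We have $H((1/2,t),(1/2,t'))\le f_{t'}(1/2)-f_t(1/2)$. So the proof of Lemma \ref{Lem.Ydef}, with Lemma \ref{Lem.Stationary}(d) in place of \eqref{Eq.Unpinned}, gives $\E Y'\le CR$.

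An {\em excursion} is a path from position $y$ to position $y$ with all vertices in $[0,y)$. Call it {\em profitable} if it visits the wall and is strictly longer than every excursion with the same endpoints that does not. Cut a profitable excursion in $J$ just before its first and just after its last visit to the wall. By Lemma \ref{Lem.Upper} with $r=R$, its length is at most
\[
2R\Lambda-20(y-1/2)/R+Y'.
\]
If $A\ge2C_0$, Lemma \ref{Lem.Connect} gives a competitor that avoids the wall and has length at least $-R\Lambda'$. By Markov's inequality, we can fix $A$ so large that $J$ contains a profitable excursion with probability at most $1/2$. The same way of cutting shows that every path in $J$ with vertices in $[0,y)$ has length at most
\[
Y''=2R\left(\Lambda+(4A)^{1/8}\right)+Y',\qquad\mbox{and}\quad\E Y''\le CR.
\]

\step{2} Put $\tau_0=0$. Let $\tau_{i+1}$ be the smaller of $\tau_i+R^3$ and the first time $t$ such that $[\tau_i,t]$ contains a profitable excursion. These are stopping times for the filtration of the weights. Given the past, $\tau_{i+1}=\tau_i+R^3$ with probability at least $1/2$. Hence
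\[
\E\,\#\{i:\tau_i<n\}\le2(nR^{-3}+1).
\]
Let $Y_i''$ and $\Lambda'_i$ be the variables of Step 1 for the interval $[\tau_i,\tau_i+R^3]$.

Take an $H^w$-geodesic from $(y,0)$ to $(y,n)$, and consider its maximal excursions. We may assume that those which visit the wall are profitable, since the others can be replaced without loss. Cut them at the times $\tau_i$. A profitable excursion contained in $[\tau_i,\tau_{i+1}]$ must end at $\tau_{i+1}$, so this interval contains at most two of the pieces. Each has length at most $Y''_i$. Replace each piece by a path from position $y$ to position $y$ over the same time interval, given by the left-sided version of Lemma \ref{Lem.Connect}. The outcome is a path from $(y,0)$ to $(y,n)$ that avoids the wall. Therefore
\[
H^w((y,0),(y,n))\le T^w((y,0),(y,n))+2\sum_{i:\tau_i<n}\left(Y''_i+R\Lambda'_i\right).
\]
Given the weights before $\tau_i$, the $i$-th summand has mean at most $CR$. Taking expectations and using \eqref{Eq.Unpinned}, we get \eqref{Eq.WallDefect}.

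\step{3} The variables $H^w(\gamma_{is},\gamma_{(i+1)s})$ are identically distributed and bounded below. They are integrable, because $H^w(\gamma_0,\gamma_s)$ is at most $\hat W(\gamma[0,s])$ plus the sum of $|\xi_v|$ over the strip during $[0,s]$. Let $\Sigma_k$ be their sum over $0\leq i<k$. Then $\Sigma_k/k$ is uniformly integrable. Put $\ell=2\lceil k^{1/2}\rceil$. With probability tending to one as $k\to\infty$, both $\gamma(0)$ and $\gamma(ks)$ are within $\ell-1$ of $y$. On this event
\[
\Sigma_k\le H^w((y,-\ell),(y,ks+\ell))+C\ell,
\]
and the right side is always at least $-C(ks+\ell)$.Divide by $k$, take expectations on this event, apply \eqref{Eq.WallDefect} and let $k\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop.Additive}}\label{S4.2}
We construct a superadditive sequence of linear growth, and then bound its failure to be additive from below.

\step{1} For even $s\geq 2$ define
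\[
a_R(s)=\sum_{w\in\cW}\E\left[H^w(\gamma_0,\gamma_s)-\hat W^w(\gamma[0,s])\right]\ge0.
\]
Since $|\cW|\le CR^2$, Lemma \ref{Lem.WallDefect} gives $\sum_w\E H^w(\gamma_0,\gamma_s)\le Cs$. Each vertex $v$ lies in at most $b+1$ of the strips, and a defect lowers its weight by at most $\omega_v+B$. So by \eqref{Eq.MeanGamma}
\[
\sum_{w\in\cW}\E\,\hat W^w(\gamma[0,s])\ge|\cW|\,\E\,\hat W(\gamma[0,s])-(b+1)\left(\E\,\hat W(\gamma[0,s])+(B+2)s\right)\ge-Cs.
\]
Thus $0\le a_R(s)\le Cs$ uniformly in $R$. By stationarity in time,
\begin{equation}\label{Eq.Defect}
a_R(s)-a_R(\sigma)-a_R(s-\sigma)=\sum_{w\in\cW}\E\left[H^w(\gamma_0,\gamma_s)-H^w(\gamma_0,\gamma_\sigma)-H^w(\gamma_\sigma,\gamma_s)\right],
\end{equation}
and the variables in brackets are non-negative. Choose a sequence $R\to\infty$ along which $a_R(s)$ converges to a limit $a(s)$ for every even $s$. Then $a$ is superadditive and $0\le a(s)\le Cs$. By Fekete's lemma $a(s)/s$ has a finite limit, and hence
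\begin{equation}\label{Eq.Fekete}
a(s)-a(\sigma)-a(s-\sigma)=o(s)\quad\mbox{as }\min(\sigma,s-\sigma)\to\infty.
\end{equation}

\step{2} Fix $\kappa>0$. We claim that there is $K$ such that $\P(\mathsf{Reg}_w)\ge1-\kappa$ for all large $s$, all $R$ large in terms of $s$, and all $w\in\cW$. For such $R$, no path of duration $s$ that starts within $Kr^2$ of $w$ can reach the wall. So the lower bound on $H_w(x_0,x_0')$ follows from Proposition \ref{Prop.DL}(a). For paths that avoid the wall, \eqref{Eq.Reg} follows from Lemma \ref{Lem.Upper}. For fixed $s$ there are finitely many paths on $[0,s]$ that visit the wall. Their lengths are tight as $R\to\infty$, while $\psi$ tends to infinity at their endpoints, uniformly in $w\in\cW$. This proves the claim.

Let $E^w\in\mathcal{F}$ be the translate of $E_{\sigma,s}$ by $w$, which has the same probability. Suppose that $E^w$ holds, $\gamma(0)\in w+r^2I$ and $\gamma(s)\in w+r^2I'$. As the wall is out of reach, $\gamma[0,s]$ is an unperturbed geodesic, and the three passage times in \eqref{Eq.Defect} agree with those of $T^w$. So the bracket in \eqref{Eq.Defect} is at least $\alpha r$. Proposition \ref{Prop.Steer} now gives
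\[
a_R(s)-a_R(\sigma)-a_R(s-\sigma)\ge\alpha r\sum_{w\in\cW}\beta_w\,\P(E^w\cap\mathsf{Reg}_w)\ge c\alpha s\left(\P(E_{\sigma,s})-\kappa\right)_+,
\]
where $c$ does not depend on $\sigma$, $s$ or $R$. Let $R\to\infty$ along our sequence and compare with \eqref{Eq.Fekete}. We find $\limsup\P(E_{\sigma,s})\le\kappa$, and $\kappa$ was arbitrary. \qed

\section{Convergence to the directed landscape}\label{S5}
Define $\cM_r$ from $T^0$ in the way that $\cL_r$ was defined from $T$. In Sections \ref{S5.1}--\ref{S5.3}, positions, times and lengths are measured in units of $r^2$, $r^3$ and $r$. We put
\begin{align*}
\cK_K&=\{(x,s;y,t):|x|,|y|,|s|,|t|\le K,\ t-s\ge1/K\},\\
\cU&=\{(x,s;y,t):s<t,\ x\ne0,\ y\ne0\}.
\end{align*}
We construct subsequential limits of $\cM_r$ on $\cU$ in Section \ref{S5.1} and identify them in Section \ref{S5.2}. The results of Section \ref{S1.2} then follow quickly.

\subsection{Subsequential limits}\label{S5.1}
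Fix $K\ge1$. For $\zeta\in(0,1)$ let $\Omega_r(\zeta)$ be the supremum of the negative part of $\cM_r(x,s;y,t)$, over $(x,s),(y,t)\in[-K,K]^2$ with $\zeta\le t-s\le2\zeta$ and $|x-y|\le\zeta^{2/3}/4$. Below, ``either model'' refers to the lengths $W$ and $W^0$.

\begin{lemma}\label{Lem.Apriori}
Fix $K\ge1$ and $K_1,\eta,\kappa>0$.
\begin{enumerate}
\item[(a)] We have $\limsup_{r\to\infty}\E\,\Omega_r(\zeta)\le C\zeta^{1/4}$, and $\sup_{\cK_K}|\cM_r|$ is tight as $r\to\infty$.
\item[(b)] There are $K_2,\zeta>0$ such that for large $r$ the following holds with probability at least $1-\kappa$. Every path with endpoints in $[-K,K]^2$ and length at least $-K_1$ in either model stays in $[-K_2,K_2]$, and moves by less than $\eta$ in any time interval of length at most $\zeta$.
\item[(c)] There is $\zeta>0$ such that for large $r$ the following holds with probability at least $1-\kappa$. We have $\cM_r(x,s;y,t)=\cL_r(x,s;y,t)$ whenever $|s|,|t|\le K$, $0<t-s\le\zeta$, and either $x,y\ge\eta$ or $x,y\le-\eta$.
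\item[(d)] $\lim_{|x|\to\infty}\limsup_{r\to\infty}\P(\cM_r(x,0;x,1)\ne\cL_r(x,0;x,1))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut a path that visits the strip just before its first and just after its last visit. Lemmas \ref{Lem.Upper} and \ref{Lem.Ydef}, applied at the scale $(2K)^{1/3}r$, give a tight family $Y_r$ with the following property. In either model, every path in the time interval $[-K,K]$ from position $x$ to position $y$ has length at most
\begin{equation}\label{Eq.AllPaths}
Y_r+C|x|^{1/8}+C|y|^{1/8}.
\end{equation}

(a) Apply Lemma \ref{Lem.Connect} to a box containing $[-K,K]^2$. Two points on the same side of the strip are joined by the path that stays away from the strip. In any other case we go from each endpoint to the nearest edge of the strip, using half of the available time less a bounded number of lattice steps. We leave or cross the strip in a bounded number of steps, at cost $O(1/r)$. The lemma applies to both halves because $\zeta^{2/3}/4<(\zeta/2)^{2/3}/2$. This proves the bound on $\E\Omega_r(\zeta)$.

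If $\zeta$ is small in terms of $K$, the segment between the two points of any pair in $\cK_K$ splits into at most $2K/\zeta$ pairs of the kind used to define $\Omega_r(\zeta)$. So $\cM_r\ge-2K\Omega_r(\zeta)/\zeta$ on $\cK_K$. The upper bound is \eqref{Eq.AllPaths}.

(b) If the conclusion fails, the path has a subpath $\pi'$ that avoids the strip, stays in $[-K_2-1,K_2+1]$, and is of one of two types. Either $\osc(\pi')\ge K_2-K-1$, or $\pi'$ has duration at most $\zeta$ and $\osc(\pi')\ge\eta/3$. Applying \eqref{Eq.AllPaths} to the two remaining pieces, we see that $\pi'$ has length at least
\[
-K_1-2Y_r-CK_2^{1/8}.
\]
By Lemma \ref{Lem.Upper}, paths of the first type have length at most $C\Lambda-cK_2$ once $K_2$ is large. So we can fix $K_2$ such that they are excluded with probability $1-\kappa/2$. A path of the second type lies in one of $C/\zeta$ fixed time intervals of length $2\zeta$. Apply Lemma \ref{Lem.Upper} to each of them at the scale $(2\zeta)^{1/3}r$, and let $\Lambda_{\max}$ be the largest of the resulting variables. Then $\E\Lambda_{\max}\le C\log(2/\zeta)$, and the length of $\pi'$ is at most
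\[
C\zeta^{1/3}\Lambda_{\max}-c\eta\zeta^{-1/3}+CK_2^{1/8}.
\]
This excludes the second type with probability $1-\kappa/2$ when $\zeta$ is small.

(c) By Lemma \ref{Lem.Connect}, the geodesics from $(\eta/2,s)$ to $(\eta/2,t)$ in either model have lengths bounded below by a tight variable, uniformly in $s<t$ in $[-K,K]$. We may assume $\eta\leq 1$. By (b), with high probability they all stay in $(\eta/4,3\eta/4)$ when $t-s\le\zeta$. Consider a path on $[s,t]$ with $x,y\ge\eta$. Each of its portions to the left of such a geodesic can be replaced by the corresponding portion of the geodesic, without loss of length. So in both models the passage time is the maximum over paths to the right of the strip, and on these the models agree. The case $x,y\le-\eta$ is symmetric.

(d) Apply Lemma \ref{Lem.Upper} centered at $x$, and Lemma \ref{Lem.Ydef}. In either model, a path from $(x,0)$ to $(x,1)$ that visits the strip has length at most $2\Lambda+Y/r-10|x|+1$ for large $r$. By Lemma \ref{Lem.Connect}, some path that avoids the strip has length at least $-C\Lambda'$. These variables are tight uniformly in $x$.
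\end{proof}

\begin{lemma}\label{Lem.Limits}
Every sequence $r\to\infty$ has a subsequence along which $(\cL_r,\cM_r)$ converges in law to a pair $(\cL,\cM)$ of continuous functions, uniformly on compact subsets of $\R^4_\uparrow$ and $\cU$ respectively. Put $D=\cM-\cL$ on $\cU$. Almost surely the following statements hold.
\begin{enumerate}
\item[(i)] $\cM(p;q)\ge\cM(p;m)+\cM(m;q)$ whenever the three pairs lie in $\cU$.
\item[(ii)] Every $(y,t)$ with $y\ne0$ has a neighborhood such that $D(p;q)=0$ for all $(p;q)\in\cU$ with $p$ and $q$ in this neighborhood.
\item[(iii)] If $(p;q)\in\cU$ is rational, and $m=(z,u)$ is an interior point of its $\cL$-geodesic with $u$ rational and $z\ne0$, then $D(p;q)=D(p;m)+D(m;q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $K$ and $\eta$. We work on the event that $|\cM_r|\le K_1$ on $\cK_{K+1}$ and that the conclusions of Lemma \ref{Lem.Apriori}(b) and (c) hold for $K+1$ with some $\zeta\le1/K$. The probability of this event can be made close to one. Let $(p;q)\in\cK_K$, with $q=(y,t)$ and $|y|\ge3\eta$. Let $q_1,q_2$ be within $\min(\eta,\zeta/4)$ of $q$. Let $m$ be the point at time $t-\zeta/2$ of a perturbed geodesic from $p$ to $q_1$. By (b) its position is within $2\eta$ of $y$. By (c),
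\[
\cM_r(p;q_1)=\cM_r(p;m)+\cL_r(m;q_1),\qquad\cM_r(p;q_2)\ge\cM_r(p;m)+\cL_r(m;q_2).
\]
So $\cM_r(p;q_1)-\cM_r(p;q_2)$ is bounded by the modulus of continuity of $\cL_r$ on a fixed compact subset of $\R^4_\uparrow$. The same argument applies to the first variable. Thus $\cM_r$ is asymptotically equicontinuous in probability on compact subsets of $\cU$. With Lemma \ref{Lem.Apriori}(a) and Proposition \ref{Prop.DL}(a), this gives subsequential limits. Property (i) holds before the limit, and (ii) follows from Lemma \ref{Lem.Apriori}(c).

For (iii), fix rational $p=(x,s)$, $q=(y,t)$ and $u\in(s,t)$. Since $\cL$ is additive along its geodesics, a failure of (iii) means by (i) that $z\neq 0$ and $\cM(p;q)-\cM(p;m)-\cM(m;q)>0$. Suppose that with positive probability $z\neq 0$ and this quantity exceeds $2\alpha$. Choose $s_r,u_r,t_r$ converging to $s,u,t$ that correspond to even lattice times. Let $p',q'$ be points at times $s_r,t_r$ with positions within $\eta$ of $x,y$. Let $m'$ be the point at time $u_r$ of their unperturbed geodesic. By Lemma \ref{Lem.Apriori}(b), the positions of all these $m'$ are jointly tight. They maximize $\cL_r(p';\cdot)+\cL_r(\cdot;q')$, and by Proposition \ref{Prop.DL}(b) the point $m$ is the only maximizer of $\cL(p;\cdot)+\cL(\cdot;q)$ at time $u$. In a Skorohod coupling, the $m'$ therefore converge to $m$ uniformly in probability, as $r\to\infty$ and then $\eta\to0$. Since $\cM$ is continuous on $\cU$, there is $\eta>0$ such that
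\[
\cM_r(p';q')-\cM_r(p';m')-\cM_r(m';q')\ge\alpha\quad\mbox{for all such }p',q'
\]
has probability bounded away from zero along the subsequence. After an even time shift and a change of units by a constant factor, this contradicts Proposition \ref{Prop.Additive}.
\end{proof}

\subsection{Identification of the limit}\label{S5.2}

\begin{proposition}\label{Prop.Rigid}
In Lemma \ref{Lem.Limits}, almost surely $D=0$ on $\cU$.
\end{proposition}
\begin{proof}
We show that $D$ is constant on each of the four components of $\cU$, and then compute the constants.

\step{1} Fix a rational $p=(x,s)$ with $x\ne0$. Let $O$ be one of the two open quadrants $\{(y,t):\pm y>0,\ t>s\}$. Take any $q=(y,t)\in O$ and rational $q_n\in O$ with $q_n\to q$. Pass to a subsequence as in Proposition \ref{Prop.DL}(c), and let $\Gamma$ be the limiting geodesic from $p$ to $q$. Choose a rational $u\in(s,t)$ so close to $t$ that $m=(\Gamma(u),u)$ lies in $O$ and in the neighborhood of $q$ given by (ii). For large $n$ the geodesic from $p$ to $q_n$ passes through $m$, and (ii) and (iii) give
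\[
D(p;q_n)=D(p;m)+D(m;q_n)=D(p;m).
\]
By continuity, $D(p;q)=D(p;q_n)$ for large $n$. So every value of $D(p;\cdot)$ on $O$ is attained at a rational point. A continuous function with countable range on a connected set is constant. Hence $D(p;\cdot)$ is constant on $O$.

By continuity this extends to all $p$ with $x\ne0$, and the same argument applies with the roles of $p$ and $q$ exchanged. If $(p;q)$ and $(p';q')$ lie in the same component of $\cU$, choose $q''$ on the side of $q$ and later than both pairs. Then $D(p;q)=D(p;q'')=D(p';q'')=D(p';q')$. So $D(x,s;y,t)$ depends only on the signs of $x$ and $y$. We call its four values $D_{++},D_{--},D_{+-},D_{-+}$.

\step{2} Lemma \ref{Lem.Apriori}(d) gives $D_{++}=D_{--}=0$. For small $\zeta$ put
\[
p=(\zeta^{2/3}/8,0),\qquad m=(-\zeta^{2/3}/8,\zeta),\qquad q=(\zeta^{2/3}/8,2\zeta).
\]
By scaling, $\cL(p;m)$, $\cL(m;q)$ and $\cL(p;q)$ tend to zero in probability as $\zeta\to0$. By Lemma \ref{Lem.Apriori}(a) and Fatou's lemma, so do the negative parts of $\cM(p;m)$ and $\cM(m;q)$. Hence $D_{+-}\ge0$ and $D_{-+}\ge0$. On the other hand, (i) gives
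\[
D_{+-}+D_{-+}\le D_{++}+\cL(p;q)-\cL(p;m)-\cL(m;q),
\]
and the right side tends to zero. So both constants vanish.
\end{proof}

\subsection{Proof of Theorem \ref{Thm.Main}}\label{S5.3}
Lemma \ref{Lem.Limits} and Proposition \ref{Prop.Rigid} show that $\cM_r-\cL_r\to0$ in probability, uniformly on compact subsets of $\cU$. It remains to include endpoints near the defect. For $p=(x,s)$ put $p^\pm=(x+\epsilon_x\zeta^{2/3}/4,s\pm\zeta)$, where $\epsilon_x=1$ for $x\ge0$ and $\epsilon_x=-1$ otherwise. Define $\Omega_r(\zeta)$ with $K+1$ in place of $K$, and let $\zeta<1/(4K)$. Concatenating paths, we get for $(p;q)\in\cK_K$
\[
\cM_r(p^+;q^-)-2\Omega_r(\zeta)\le\cM_r(p;q)\le\cM_r(p^-;q^+)+2\Omega_r(\zeta).
\]
For fixed $\zeta$, the pairs $(p^\pm;q^\mp)$ lie in a compact subset of $\cU$. Hence, up to an error that tends to zero in probability as $r\to\infty$,
\[
\sup_{\cK_K}|\cM_r-\cL_r|\le2\Omega_r(\zeta)+\max_\pm\sup_{(p;q)\in\cK_K}\left|\cL_r(p^\pm;q^\mp)-\cL_r(p;q)\right|.
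\]
By Lemma \ref{Lem.Apriori}(a) and Proposition \ref{Prop.DL}, the right side tends to zero in probability as $r\to\infty$ and then $\zeta\to0$. Taking $r=N^{1/3}$ gives \eqref{Eq.Main}, since $K$ is arbitrary. The remaining assertions follow from \eqref{Eq.Main}, Proposition \ref{Prop.DL}(a) with $r=(2N)^{1/3}$, and \cite{Joh}. \qed

\subsection{Proofs of the corollaries}\label{S5.4}

\begin{proof}[Proof of Corollary \ref{Cor.Fast}]
Let $\rho_x$ be the rate of the bond $(x,x+1)$. The process corresponds to the defect $\xi_v=\omega'_v/\rho_{x(v)}$, where $\omega'$ is an independent copy of $\omega$. Since $\xi\le\omega'$, we have $\mu(\xi)=4$. Moreover $\P(J_t\ge N)=\P(G^\xi((1,1),(N,N))\le t)$. Apply Theorem \ref{Thm.Main} with $N=\lceil t/4-2^{-4/3}t^{1/3}z\rceil$, for which $t=4N+(z+o(1))2^{4/3}N^{1/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.Critical}]
The function $h\mapsto\mu(\xi+h)$ is non-decreasing and $2$-Lipschitz. It equals $4$ when $\xi+h\le0$. It is at least $h-B$ for $h\geq B$, as we see from a path through all diagonal vertices. So the set where it equals $4$ is a closed half-line $(-\infty,h_c]$, and Theorem \ref{Thm.Main} applies on it.
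\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.Pin}]
Suppose for a contradiction that $\mu(\xi)=4$.

(1) Apply Theorem \ref{Thm.Main} to $\xi$ and to $\omega'$. This shows that \eqref{Eq.Main} holds with $G^{\omega'}$ in place of $G$. The weights that define $G^{\omega'}$ are i.i.d.\ $\Exp(1)$. For $|k|\le KN^{2/3}$ let $\Gamma_k$ be their geodesic from $(k,-k)$ to $(N+k,N-k)$. Let $L_k$ be the number of its diagonal vertices, and $L_k'$ the sum of $\min(\chi_v,1)$ over them. Since $L'_k$ is at most the value of $G^\xi-G^{\omega'}$ at the endpoints of $\Gamma_k$, we get $N^{-1/3}\max_kL'_k\to0$ in probability.

By \cite[Lemma 2.18]{GZ}, see also \cite[Section 3]{SSZ}, the probability that some geodesic between two diagonal vertices of $[0,N]^2$ has more than $zN^{1/3}$ diagonal vertices is at most $Ce^{-cz}$. So the convergence also holds in mean, and $\sum_k\E L'_k=o(N)$. On the other hand, $\E L_k'=\E[\min(\chi_v,1)]\,\E L_k$. By translation invariance, $\sum_k\E L_k$ is the expected number of vertices of $\Gamma_0$ with $x(v)$ even and $|x(v)|\le2KN^{2/3}$. By Lemmas \ref{Lem.Upper} and \ref{Lem.Connect}, this is at least $N/2$ when $K$ is large. This is a contradiction.

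(2) Let $v=(i,i)$ with $1\le i\le N$, and let $v'=(2N,2N)$. We have
\[
G^\xi(v,v')=\xi_v+\max\left(G^\xi(v+e_1,v'),G^\xi(v+e_2,v')\right),
\]
and likewise for $G$. So \eqref{Eq.Main} implies that $N^{-1/3}\max_v|\xi_v-\omega_v|\to0$ in probability, and hence $N^{-1/3}\max_v\xi_v\to0$. For i.i.d.\ variables this forces $N\P(\xi_v>N^{1/3})\to0$, contrary to the assumption.
\end{proof}

\begin{thebibliography}{HTdN03}

\bibitem[BR01]{BR} J.~Baik and E.~M. Rains. Symmetrized random permutations. In {\em Random matrix models and their applications}, MSRI Publ. 40, 2001.

\bibitem[BCS06]{BCS} M.~Bal\'azs, E.~Cator, and T.~Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. {\em Electron. J. Probab.}, 11, 2006.

\bibitem[BK94]{BK} L.~Balents and M.~Kardar. Disorder-induced unbinding of a flux line from an extended defect. {\em Phys. Rev. B}, 49, 1994.

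\bibitem[BGH21]{BGH} R.~Basu, S.~Ganguly, and A.~Hammond. Fractal geometry of Airy$_2$ processes coupled via the Airy sheet. {\em Ann. Probab.}, 49, 2021.

\bibitem[BGZ21]{BGZ} R.~Basu, S.~Ganguly, and L.~Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. {\em Comm. Math. Phys.}, 383, 2021.

\bibitem[BSS17]{BSaS} R.~Basu, S.~Sarkar, and A.~Sly. Invariant measures for TASEP with a slow bond. arXiv:1704.07799.

\bibitem[BSS14]{BSS} R.~Basu, V.~Sidoravicius, and A.~Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

\bibitem[BGH22]{BaGH} E.~Bates, S.~Ganguly, and A.~Hammond. Hausdorff dimensions for shared endpoints of disjoint geodesics in the directed landscape. {\em Electron. J. Probab.}, 27, 2022.

\bibitem[BFO20]{BFO} D.~Betea, P.~L. Ferrari, and A.~Occelli. Stationary half-space last passage percolation. {\em Comm. Math. Phys.}, 377, 2020.

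\bibitem[Bha20]{Bha} M.~Bhatia. Moderate deviation and exit time estimates for stationary last passage percolation. {\em J. Stat. Phys.}, 181, 2020.

\bibitem[CLST12]{CLST} O.~Costin, J.~L. Lebowitz, E.~R. Speer, and A.~Troiani. The blockage problem. arXiv:1207.6555.

\bibitem[DDY26]{DDY} S.~Das, E.~Dimitrov, and Z.~Yang. Pinning in non-critical half-space geometric last passage percolation. arXiv:2603.24616.

\bibitem[DZ24]{DasZhu} S.~Das and W.~Zhu. The half-space log-gamma polymer in the bound phase. {\em Comm. Math. Phys.}, 405, 2024.

\bibitem[DOV22]{DOV} D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag. The directed landscape. {\em Acta Math.}, 229, 2022.

\bibitem[DSV22]{DSV} D.~Dauvergne, S.~Sarkar, and B.~Vir\'ag. Three-halves variation of geodesics in the directed landscape. {\em Ann. Probab.}, 50, 2022.

\bibitem[DV21]{DV} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

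\bibitem[DZ26]{DaZ} D.~Dauvergne and L.~Zhang. The directed landscape in half-space. arXiv:2604.10020.

\bibitem[DZ25]{DZ} E.~Dimitrov and Z.~Zhou. Curve separation in supercritical half-space last passage percolation. arXiv:2510.07508.

\bibitem[EJS20]{EJS} E.~Emrah, C.~Janjigian, and T.~Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. Preprint, 2020.

\bibitem[Fel71]{Fel} W.~Feller. {\em An introduction to probability theory and its applications, Vol. II}. Wiley, second edition, 1971.

\bibitem[GZ22]{GZ} S.~Ganguly and L.~Zhang. Discrete geodesic local time converges under KPZ scaling. Preprint, 2022.

\bibitem[HTdN03]{HTdN} M.~Ha, J.~Timonen, and M.~den Nijs. Queuing transitions in the asymmetric simple exclusion process. {\em Phys. Rev. E}, 68, 2003.

\bibitem[HN95]{HN} T.~Hwa and T.~Nattermann. Disorder-induced depinning transition. {\em Phys. Rev. B}, 51, 1995.

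\bibitem[JL92]{JL92} S.~A. Janowsky and J.~L. Lebowitz. Finite-size effects and shock fluctuations in the asymmetric simple-exclusion process. {\em Phys. Rev. A}, 45, 1992.

\bibitem[JL94]{JL94} S.~A. Janowsky and J.~L. Lebowitz. Exact results for the asymmetric simple exclusion process with a blockage. {\em J. Stat. Phys.}, 77, 1994.

\bibitem[Joh00]{Joh} K.~Johansson. Shape fluctuations and random matrices. {\em Comm. Math. Phys.}, 209, 2000.

\bibitem[SSZ21]{SSZ} S.~Sarkar, A.~Sly, and L.~Zhang. Infinite order phase transition in the slow bond TASEP. arXiv:2109.04563.

\bibitem[Sep18]{Sep} T.~Sepp\"al\"ainen. The corner growth model with exponential weights. In {\em Random growth models}, Proc. Sympos. Appl. Math. 75, 2018.

\end{thebibliography}

\end{document}
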